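\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\R{\mathcal{R}}
\def\O{\mathcal{O}}
\def\eps{\varepsilon}
\def\col{\colon}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}

\begin{document}
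\setcounter{tocdepth}{1}

\title{On the hyperbolicity of moduli spaces of roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $g\ge2$ and $n\ge0$. We prove that all but finitely many components of the moduli spaces of roots on $n$-pointed curves of genus $g$ are of general type and satisfy the Green--Griffiths--Lang conjecture. Apart from the boundary, the exceptional sets all lie over one proper closed subset of $M_{g,n}$. The same holds for the division covers of a simple principally polarized abelian scheme of maximal variation. We deduce that the Bombieri--Lang conjecture implies Silverman's specialization theorem for the rational points of a base of any dimension, for such abelian schemes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a sequence of integers $\R=(a_1,\dots,a_n,\ell)$, the $r$-th roots of $\omega_C^{\ell}(\sum a_ip_i)$ on smooth pointed curves form a finite \'etale cover $\M^r_{g,n}(\R)$ of $\M_{g,n}$. These covers were compactified by Cornalba \cite{Co}, Jarvis \cite{Ja}, and Caporaso, Casagrande and Cornalba \cite{CCC}. Their birational type has been studied for small $r$, notably for spin curves in \cite{Fa} and \cite{FV}, for Prym curves in \cite{FL}, and for cube roots of the trivial sheaf in \cite{CEFS}.

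For full level structures much more is known. Mumford \cite{Mu} proved that locally symmetric varieties of large level are of general type, and Nadel \cite{Na} proved that their entire curves lie in the boundary. Brunebarbe \cite{Br1}, \cite{Br2} and Abramovich and V\'arilly-Alvarado \cite{AV} proved that, for moduli of abelian varieties of large level, all subvarieties are of general type. These proofs use that the cover is highly ramified along the whole boundary.

This property fails for roots. Abreu, Pacini and Secco \cite{APS} attach to each boundary point a tropical root, encoded by a $\ZZ/r\ZZ$-valued flow $\varphi$ on the dual graph. The ramification index at an edge $e$ is $r/\gcd(r,\varphi(e))$. A flow can vanish on a loop, so unramified boundary divisors exist for every $r$. The same obstacle is met in the geometric torsion conjecture. Bakker and Tsimerman \cite{BT} overcame it for abelian varieties with real multiplication. Recently Looper and Yap \cite{LY} proved the torsion conjecture and the Lang--Silverman conjecture over function fields of complex curves, and Gao and Gu \cite{GG} gave a second proof with explicit bounds. These last results control algebraic curves in the moduli spaces.

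Our goal is to control subvarieties of every dimension, as well as transcendental entire curves, uniformly in $r$ and $\R$. We do not need the finer description of the skeleton asked for in \cite{APS}. The tropical input is only that, along a divisor, a tropical root has integral periods on the cycles of the tropical curve.

\subsection{The results}

Let $g\ge2$, and let $\ol M$ be a connected component of the coarse space of Jarvis' compactification of $\M^r_{g,n}(\R)$. The \emph{order} of $\ol M$ is the order of the universal root modulo the group generated by $\omega_C,p_1,\dots,p_n$. It equals $r$ if $\gcd(r,a_1,\dots,a_n,\ell)=1$. Up to isomorphism, there are finitely many components of each order (Lemma \ref{lem:order}).

\begin{theorem*}[Theorem \ref{thm:main}]
There are an integer $r_0$ and a proper Zariski closed subset $Z\subset M_{g,n}$, depending only on $g$ and $n$, with the following property. Let $\ol M$ be a component of order at least $r_0$, for any $r$ and $\R$, and let $M^\circ\subset\ol M$ be the preimage of $M_{g,n}\setminus Z$.
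\begin{enumerate}[(i)]
\item Every holomorphic map $\CC\to\ol M$ whose image meets $M^\circ$ is constant.
\item Every subvariety of $\ol M$ of positive dimension meeting $M^\circ$ is of general type.
\end{enumerate}
\end{theorem*}

Thus $\ol M$ is of general type and satisfies the Green--Griffiths--Lang conjecture in its strong form. A pointed curve lies in $Z$ only if its Jacobian has a nontrivial factor of bounded degree, or if $\omega_C,p_1,\dots,p_n$ satisfy a nontrivial relation with bounded coefficients. Neither kind of exception can be dropped in general, and the theorem is false in genus one (Remark \ref{rem:sharp}).

Theorem \ref{thm:abelian} is the same statement for the covers obtained by dividing sections of an abelian scheme. Both theorems have arithmetic consequences. By the \emph{Bombieri--Lang conjecture} we mean the statement that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense.

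\begin{corollary*}[Corollary \ref{cor:lang}]
Assume the Bombieri--Lang conjecture, and let $k$ be a number field.
\begin{enumerate}[(i)]
\item The classes $\omega_C,p_1,\dots,p_n$ are linearly independent in $\Pic(C)$ for all $n$-pointed curves of genus $g$ over $k$ outside $Z$, except for finitely many $\ol k$-isomorphism classes.
\item Let $A\to S$ be a principally polarized abelian scheme over a smooth $k$-variety of positive dimension, with generically finite period map and simple geometric generic fiber. Then the points $s\in S(k)$ for which $A(S)\to A_s(k)$ is not injective are not Zariski dense.
\end{enumerate}
\end{corollary*}

Item (ii) is known unconditionally for $\dim S=1$ by Silverman \cite{Si}, and for $\dim S\le\dim A_s$ by Ge \cite[Theorem 9.4]{Ge}. The latter condition never holds for the Jacobian over $\M_{g,n}$. This corollary is the only conditional statement in the paper. Its analogue over the field of meromorphic functions on $\CC$ is unconditional (Corollary \ref{cor:mero}).

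The main step is an inequality of Lang--Silverman type in the pseudo-effective cone. Let $P$ be a section of a principally polarized abelian scheme of dimension $g$ over an open subset of a smooth projective variety $Y$. Let $\lambda$ be the Hodge class, $D$ the reduced divisor of bad reduction, and $h$ a class bounding the N\'eron--Tate height of $P$ in the sense of Definition \ref{def:height}.

\begin{theorem*}[Theorem \ref{thm:theta}]
For every $\eps>0$ there are constants $N$ and $C$, depending only on $g$ and $\eps$, such that $\eps\lambda+Ch-D$ is pseudo-effective, unless in every fiber one of $P,2P,\dots,NP$ lies in a proper abelian subvariety of degree at most $N$.
\end{theorem*}

To prove it we evaluate a basis of theta functions at multiples of $P$ and take the determinant. The use of such determinants, and the division of the bad places into three types, come from \cite{LY}, which builds on Hindry and Silverman \cite{HS}; see also David \cite{Da}. In \cite{LY} the local estimates are made uniform by a degeneration along ultrafilters. We use an orthonormal basis instead. This gives explicit local estimates and a quasi-plurisubharmonic function on a base of any dimension.

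Dirichlet's approximation theorem then produces, from a root of large order, a section $P$ for which $h$ is small. So $D$ is small, and this replaces the missing ramification. We do not make $r_0$ explicit.

\section{Background material}

We work over $\CC$, and varieties are irreducible. We put $dd^c=\frac{i}{2\pi}\partial\ol\partial$. For a symmetric matrix $B$ we write $B[v]=v^tBv$.

\subsection{Moduli spaces of roots}\label{sec:roots}

Let $g\ge2$ and set $\N(\R)=\omega_C^\ell(\sum a_ip_i)$. For $r\ge1$ dividing $\deg\N(\R)$, we view $\M^r_{g,n}(\R)$ as the locus $L^r\cong\N(\R)$ in the relative Picard scheme over $\M_{g,n}$. So scalar automorphisms of $L$ are not counted. The coarse space of Jarvis' compactification is the normalization of $\ol M_{g,n}$ in the coarse space of $\M^r_{g,n}(\R)$.

The classes $\omega_C,p_1,\dots,p_n$ are independent on a very general pointed curve. They generate a free abelian group $\Lambda$ of sections of the Picard scheme. The \emph{order} of a connected component is the least $d\ge1$ such that $L^d$ agrees on it with an element of $\Lambda$.

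\begin{lemma}\label{lem:order}
The order of a component of $\M^r_{g,n}(\R)$ divides $r$ and is a multiple of $r/\gcd(r,a_1,\dots,a_n,\ell)$. As $r$ and $\R$ vary, there are finitely many components of a given order, up to isomorphism over $\M_{g,n}$.
\end{lemma}

\begin{proof}
The order $d$ divides $r$ because $L^r\in\Lambda$. If $L^d\cong\N(\R')$, then $d\R=r\R'$, which gives the first claim. The component is also a component of $\M^d_{g,n}(\R')$. Twisting by $\Lambda$ shows that this space depends only on $\R'$ modulo $d$.
\end{proof}

We will use the sections $Q_i=(2g-2)p_i-K_C$ of the Jacobian. Recall from \cite[Chapter XIV]{ACG} that $12\lambda-\delta$ is ample on $\ol M_g$, that $12\lambda-\delta+\psi$ is ample on $\ol M_{g,1}$, and that $\lambda$ and $\psi$ are nef. We denote by $\psi^{(i)}$ the pull-back of $\psi$ under the map $\ol M_{g,n}\to\ol M_{g,1}$ which keeps only $p_i$.

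\subsection{Positivity}\label{sec:positivity}

Let $Y$ be a smooth projective variety. For real divisor classes we write $F\preceq F'$ if $F'-F$ is pseudo-effective, that is, if it contains a closed positive current. We use the following facts.
\begin{enumerate}[(i)]
\item A class is pseudo-effective if and only if it is nonnegative on all movable curve classes. If $Y$ is not uniruled, then $K_Y$ is pseudo-effective \cite{BDPP}.
\item With respect to a movable class, a torsion-free sheaf has a semistable subsheaf of maximal slope $\mu_{\max}$, and $\mu_{\max}$ is additive under reflexive tensor products \cite{GKP}.
\item If $K_Y$ is pseudo-effective, then so is the determinant of every torsion-free quotient of $\Omega_Y$ \cite{CP}. Hence $\mu_{\max}(\Omega_Y)\le K_Y\cdot\alpha$ for every movable class $\alpha$.
\end{enumerate}

\subsection{Families of abelian varieties}\label{sec:families}

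A \emph{family} is a triple $(Y,U,A)$, where $Y$ is a smooth projective variety of positive dimension, $U$ is the complement of a simple normal crossing divisor, and $A\to U$ is a principally polarized abelian scheme of relative dimension $g$. We recall some standard facts, for which we refer to \cite{FC} and \cite{Mu}.

The period map extends to a morphism from $Y$ to the Satake compactification. We let $\lambda$ be the pull-back of the ample $\QQ$-class of modular forms of weight one. For a component $E$ of $Y\setminus U$, let $\sigma_E\in\Sp_{2g}(\ZZ)$ be the local monodromy, and set
\[
D=\sum_{\sigma_E\ne1}E.
\]
Locally on $Y\setminus D$ there is a holomorphic period matrix $\tau$. We put $G=\im\tau$ and $\varpi=-dd^c\log\det G$. The Hodge metric has logarithmic singularities. So $\varpi$ extends to a closed positive current $\Theta_\lambda=\varpi_0+dd^c\phi$, where $\varpi_0$ is a smooth form of class $\lambda$ and
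\begin{equation}\label{eq:loglog}
|\phi|=O\bigl(\log(2+|\log\|s_D\||)\bigr).
\end{equation}
Here $s_D$ is the canonical section of $\O(D)$, measured in a smooth metric.

There is an integer $e$, depending only on $g$, such that $\sigma_E^e$ is always unipotent. Near a general point of $E$, take coordinates $(t,t')$ with $E=\{t=0\}$ and make the base change $t=s^e$. Then $A$ extends to a semi-abelian scheme, and in a suitable symplectic basis
\begin{equation}\label{eq:tau}
\tau=\frac{\log s}{2\pi i}\,B+\tau_0(s,t'),\qquad B=\begin{pmatrix}B_0&0\\0&0\end{pmatrix},
\end{equation}
with $\tau_0$ holomorphic and $B_0$ integral and positive definite, possibly of size zero. If $B\ne0$, we let $\mu_E$ be the least nonzero value of $B$ on $\ZZ^g$.

Put $l=-\frac1{2\pi}\log|s|$ and fix a large $l_0$. The matrix $l_0B+\im\tau_0$ is harmonic in $s$ and positive definite on the circle $l=l_0$, hence also inside it. So, locally uniformly in $t'$, there is $c>0$ with
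\begin{equation}\label{eq:G}
G\ge(l-l_0)B+cI\qquad\text{for }l\ge l_0.
\end{equation}

Let $P$ be a section of $A$. A multiple of $P$ extends to the semi-abelian scheme at the generic point of $E$. Therefore $P$ is represented in $\CC^g/(\ZZ^g+\tau\ZZ^g)$ by
\begin{equation}\label{eq:z}
z=\tau x+w(s,t'),\qquad x\in\QQ^g,\quad Bx\in\ZZ^g,
\end{equation}
with $w$ holomorphic. The last condition holds because $P$ is single-valued, while $z$ changes by $Bx$ around $s=0$.

\begin{remark}
For a Jacobian, $B_0$ is the period matrix of the tropical curve attached to the degeneration, and $\mu_E$ is the length of its shortest cycle. The vector $x$ gives the tropicalization of $P$. The condition $Bx\in\ZZ^g$ says that this tropical divisor class has integral periods.
\end{remark}

\subsection{Betti forms}

If $P$ is locally represented by $z=\tau x_1+x_2$ with $x_1,x_2$ real, set $\alpha_P=\tau\,dx_1+dx_2$. The \emph{Betti form} of $P$ is the global semipositive form
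\[
\beta_P=dd^c\bigl(2\pi\,G^{-1}[\im z]\bigr)=\tfrac i2\,\alpha_P^t\wedge G^{-1}\ol\alpha_P
\]
on $U$. The form $\alpha_P$ is additive in $P$ and vanishes if $P$ is torsion. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
\alpha_P=\sum_{i=1}^n\eta_i\alpha_{Q_i}\ \text{ with }|\eta_i|\le\eta
\quad\Longrightarrow\quad
\beta_P\le n\eta^2\sum_{i=1}^n\beta_{Q_i}.
\end{equation}

\begin{definition}\label{def:height}
A real divisor class on $Y$ \emph{bounds the height} of $P$ if it contains a closed positive current whose restriction to $U$ is at least $\beta_P$.
\end{definition}

If $h$ bounds the height of $P$ and $h\preceq h'$, then so does $h'$.

\begin{lemma}\label{lem:height}
The following properties hold.
\begin{enumerate}[(i)]
\item Let $Q$ be a section of a family $(\ol S,S,A)$. There is a $\QQ$-line bundle $F$ on $\ol S$ whose pull-back bounds the height of $Q$ in every family induced by a morphism $(Y,U)\to(\ol S,S)$.
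\item There is $c_1=c_1(g)$ such that $c_1(\lambda+\psi)$ bounds the height of $Q_1$ in every family induced by a morphism $U\to\M_{g,1}$ which extends to $Y\to\ol M_{g,1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pull-back of the Poincar\'e bundle by $(Q,Q)$ carries the biextension metric, whose curvature is $2\beta_Q$. Extend this line bundle to $\ol S$. Near a point where the boundary is $t_1\cdots t_j=0$, the local weights of the metric are $O(\sum|\log|t_i||)$. This follows from \cite[Theorem 1.1]{BHJ}, applied on a local cover with unipotent monodromy. After twisting by a large multiple of the boundary, the weights are bounded above. Their pull-backs to $Y$ then extend as plurisubharmonic functions, which proves (i).

The same argument applies on the stack $\ol\M_{g,1}$ and gives a $\QQ$-line bundle $F$ on $\ol M_{g,1}$. For large $c$, the class $c(12\lambda+\psi)-F$ is the sum of an ample class and $c\delta$. So its pull-back to $Y$ is pseudo-effective, and we can take $c_1=12c$.
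\end{proof}

\subsection{Entire curves}\label{sec:entire}

We refer to \cite{NW} for what follows. Let $f\col\CC\to Y$ be holomorphic with Zariski dense image. For a $(1,1)$-current $\chi$ on $\CC$ put
\[
T(\chi)(\rho)=\int_1^\rho\frac{d\rho'}{\rho'}\int_{|\zeta|<\rho'}\chi .
\]
Let $\av(u)(\rho)$ be the average of a function $u$ on $|\zeta|=\rho$. Jensen's formula reads $T(dd^cu)=\frac12\av(u)+O(1)$.

For a class $F$ on $Y$, we define $T(F)$, up to $O(1)$, by pulling back a smooth representative. Let $T_0$ be this function for a fixed ample class. Then $\log\rho=O(T_0)$. If $F$ is big, then $T(F)\ge cT_0-O(1)$ for some $c>0$. If $F$ is an effective divisor, then $0\le T(f^*[F])\le T(F)+O(1)$ and $\av(-\log\|s_F\|\circ f)\le T(F)+O(1)$.

We write $a\lesssim b$ if, for every $\eps>0$, we have $a\le b+\eps T_0$ for all $\rho$ outside a set of finite measure. The calculus lemma of Nevanlinna theory gives, for a locally integrable function $\gamma\ge0$,
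\begin{equation}\label{eq:calculus}
T(\gamma\,dd^c|\zeta|^2)=O(T_0)\quad\Longrightarrow\quad\av(\log\gamma)\lesssim0.
\end{equation}

\section{Determinants of theta functions}

In this section we bound the divisor of bad reduction of a family which has a section of small height. Degrees of abelian subvarieties are taken with respect to the principal polarization.

\begin{definition}
A point $P$ of a principally polarized abelian variety $A$ is \emph{$N$-special} if $jP\in A'$ for some $1\le j\le N$ and some abelian subvariety $A'\neq A$, possibly zero, of degree at most $N$.
\end{definition}

\begin{theorem}\label{thm:theta}
For every $g\ge1$ and $\eps>0$ there are constants $N$ and $C$ with the following properties.
\begin{enumerate}[(i)]
\item A point fixed by a nontrivial automorphism of a principally polarized abelian variety of dimension $g$ is $N$-special.
\item Let $(Y,U,A)$ be a family, and let $P$ be a section whose value at some point of $U$ is not $N$-special. If $h$ bounds the height of $P$, then
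\[
D\preceq\eps\lambda+Ch.
\]
\end{enumerate}
\end{theorem}

For even $m$, let $\mathcal L_m$ be the $m$-th power of a symmetric line bundle giving the polarization. It does not depend on the choice of this bundle. We start with two lemmas on a single fiber.

\begin{lemma}\label{lem:fixed}
The fixed locus of a nontrivial automorphism $\sigma$ of a principally polarized abelian variety is contained in the zero locus of a nonzero section of $\mathcal L_8$.
\end{lemma}

\begin{proof}
The automorphism has finite order and lifts to the very ample bundle $\mathcal L_4$. So $H^0(\mathcal L_4)$ contains two eigenvectors with different eigenvalues. At a fixed point, $\sigma$ acts on the fiber of $\mathcal L_4$ by a scalar, hence one of the two sections vanishes there. We take their product.
\end{proof}

\begin{lemma}\label{lem:zero}
For every $g$ and every even $m>0$ there are $K$ and $N$ with the following property. If a nonzero section of $\mathcal L_m$ vanishes at $0,P,2P,\dots,KP$, then $P$ is $N$-special.
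\end{lemma}

\begin{proof}
Let $\mathcal X$ be the total space of the universal abelian variety with level $3$ structure. The pairs $(A,P)$ satisfying the hypothesis form a closed subset $Z_K\subset\mathcal X$, defined by a rank condition. These subsets decrease with $K$, so they stabilize. Fix $K$ in the stable range.

For $(A,P)\in Z_K$, some nonzero section vanishes on all nonnegative multiples of $P$. Their Zariski closure is a closed submonoid of $A$, hence a subgroup, and it is not $A$. So $Z_K\subset\bigcup_NW_N$, where $W_N$ is the $N$-special locus. Each $W_N$ is closed, because abelian subvarieties of bounded degree are parametrized by a scheme which is finite over the base. Since $\CC$ is uncountable, $Z_K\subset W_N$ for some $N$.
\end{proof}

Now fix a family $(Y,U,A)$, a section $P$, a positive multiple $m$ of $16$, and integers $k_j$ for $1\le j\le m^g$. On each fiber, give $\mathcal L_m$ a metric with translation invariant curvature. Choose a basis $(\vartheta_i)$ of $H^0(\mathcal L_m)$ which is orthonormal for the Haar probability measure. The function
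\[
\Psi=\log\bigl\|\det\bigl(\vartheta_i(k_jP)\bigr)\bigr\|^2\col U\to\RR\cup\{-\infty\}
\]
does not depend on these choices.

To compute $\Psi$ we use the theta functions
\[
\theta_a(z)=\sum_{u\in a+\ZZ^g}\exp\bigl(\pi im\,\tau[u]+2\pi im\,u^tz\bigr),\qquad a\in\tfrac1m\ZZ^g/\ZZ^g,
\]
with pointwise norm $\|\theta_a\|(z)=|\theta_a(z)|\exp(-\pi mG^{-1}[\im z])$. They form an orthogonal basis, and each has squared $L^2$-norm $\det(2mG)^{-1/2}$. So, if $z$ represents $P$,
\begin{equation}\label{eq:Psi}
\Psi=\log\bigl|\det\bigl(\theta_a(k_jz)\bigr)\bigr|^2+\frac{m^g}2\log\det(2mG)-2\pi m\sum_jk_j^2\,G^{-1}[\im z].
\end{equation}
If $\Psi$ is not identically $-\infty$, it follows that on $U$
\begin{equation}\label{eq:ddc}
dd^c\Psi\ge-\frac{m^g}2\varpi-m\sum_jk_j^2\,\beta_P.
\end{equation}
The coefficient of $\varpi$ grows like $m^g$. The next result shows that the order of vanishing along the boundary grows like $m^{g+1}$.

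\begin{prop}\label{prop:order}
Near a general point of a component $E=\{t=0\}$ of $Y\setminus U$ we have
\[
\Psi\le\nu_E\log|t|^2+O\bigl(\log\bigl|\log|t|\bigr|\bigr),
\]
where one can always take $\nu_E=0$. Moreover, one can take:
\begin{enumerate}[(i)]
\item $\nu_E=m^{g+1}/(80e\mu_E)$, if $B\ne0$ and $\mu_E<m$;
\item $\nu_E=m^{g+1}/(2^{g+4}e)$, if $B=0$ and $\sigma_E\ne1$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the notation of Equations \eqref{eq:tau}--\eqref{eq:z}. The middle term of Equation \eqref{eq:Psi} is $O(\log l)$. For an integer $k$, completing the square gives
\[
\|\theta_a\|(kz)\le\sum_{u\in a+\ZZ^g}\exp\bigl(-\pi m\,G[u+kx+kG^{-1}\im w]\bigr).
\]
By Equation \eqref{eq:G}, the quantity $G[G^{-1}\im w]=G^{-1}[\im w]$ is bounded. Since $G[v+v']\ge\frac12G[v]-G[v']$, a second use of Equation \eqref{eq:G} gives
\[
\|\theta_a\|(kz)\ll\sum_{u\in a+\ZZ^g}\exp\Bigl(-\frac{\pi m}2\bigl((l-l_0)B[u+kx]+c\,|u+kx|^2\bigr)\Bigr).
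\]
Suppose that $B[u+kx]\ge d_a\ge0$ for all $u\in a+\ZZ^g$ and all $k$. Then $\|\theta_a\|(kz)\ll|s|^{md_a/4}$. Expanding the determinant, we see that we can take
\begin{equation}\label{eq:nu}
\nu_E=\frac m{4e}\sum_ad_a.
\end{equation}
The choice $d_a=0$ gives the first statement.

We prove (i). Choose $v\in\ZZ^g$ with $B[v]=\mu_E$, and write $\langle\cdot\rangle$ for the distance to the nearest integer. The number $v^tBx$ is an integer by Equation \eqref{eq:z}. So for $u\in a+\ZZ^g$ the Cauchy--Schwarz inequality gives
\[
\mu_E\,B[u+kx]\ge\bigl(v^tB(u+kx)\bigr)^2\ge\langle v^tBa\rangle^2 .
\]
We can thus take $d_a=\langle v^tBa\rangle^2/\mu_E$. Since $0<v^tBv<m$, the vector $Bv$ is not divisible by $m$. Hence $a\mapsto\exp(2\pi i\,v^tBa)$ is a nontrivial character of $\frac1m\ZZ^g/\ZZ^g$, and
\[
\sum_a\langle v^tBa\rangle^2\ge\frac1{\pi^2}\sum_a\sin^2(\pi v^tBa)=\frac{m^g}{2\pi^2}\ge\frac{m^g}{20}.
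\]
Now (i) follows from Equation \eqref{eq:nu}.

We prove (ii). After the base change, $A$ extends to an abelian scheme and $P$ extends to a section. The last two terms of Equation \eqref{eq:Psi} are bounded, and the determinant is holomorphic in $(s,t')$. So it suffices to bound its order in $s$ for fixed $t'$.

The deck transformation acts on the fiber over $s=0$ by an automorphism fixing $P$. It is nontrivial, since it acts on homology by $\sigma_E^{\pm1}$. By Lemma \ref{lem:fixed}, a nonzero section $\vartheta$ of $\mathcal L_8$ on this fiber vanishes at all multiples of $P$. Extend $\vartheta$ holomorphically in $s$. The spaces $\vartheta^iH^0(\mathcal L_{m-8i})$, for $0\le i\le m/16$, form a flag of holomorphic subbundles of ranks $(m-8i)^g$. A section of the $i$-th one, evaluated at $k_jP$, is divisible by $s^i$. In a frame adapted to this flag, the determinant therefore vanishes to order at least
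\[
\sum_{i=1}^{m/16}(m-8i)^g\ge\frac m{16}\Bigl(\frac m2\Bigr)^g .
\]
This gives (ii).
\end{proof}

The components with large $\mu_E$ are handled by cusp forms, as in \cite{Mu}.

\begin{lemma}\label{lem:cusp}
There is $c_2=c_2(g)$ such that $\sum\mu_EE\preceq c_2\lambda$ in every family, where the sum is over the components with $B\ne0$.
\end{lemma}

\begin{proof}
The class $\lambda$ is ample on the Satake compactification. So for some weight $w_0=w_0(g)$ the cusp forms have no common zero in the interior. Take one, $\sum_Jc(J)e^{2\pi i\tr(J\tau)}$, which does not vanish identically on $U$. Here $J$ runs over the positive definite half-integral matrices.

Let $b$ be the size of $B_0$, and let $J_0$ be the corresponding block of $J$. We have $\det(2J_0)\ge1$, and $\mu_E\le b\,(\det B_0)^{1/b}$ by Minkowski's theorem. Hence
\[
\tr(JB)=\tr(J_0B_0)\ge b\,(\det J_0\det B_0)^{1/b}\ge\mu_E/2 .
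\]
So the cusp form is a section of $w_0\lambda$ vanishing along $E$ to order at least $\mu_E/2e$. We take $c_2=2ew_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
Choose an integer $\mu\ge2c_2/\eps$ and put $c=(80\cdot2^ge\mu)^{-1}$. Choose a multiple $m$ of $16$ with $m>\mu$ and $m\ge1/(c\eps)$. Let $K$ and $N$ be given by Lemma \ref{lem:zero}. Item (i) follows from Lemmas \ref{lem:fixed} and \ref{lem:zero}.

For (ii), write $D=D'+D''$, where $D''$ is the sum of the components with $B\ne0$ and $\mu_E>\mu$. Lemma \ref{lem:cusp} gives $D''\preceq\frac\eps2\lambda$.

By Lemma \ref{lem:zero}, we can choose $k_1,\dots,k_{m^g}\in[0,K]$ such that $\Psi$ is not identically $-\infty$. Let $\Theta_h$ be a current of class $h$ as in Definition \ref{def:height}, and put
\[
\Theta=\frac{m^g}2\Theta_\lambda+m^{g+1}K^2\Theta_h,\qquad\nu=cm^{g+1}.
\]
On a small open subset of $Y$, let $\phi_\Theta$ be a plurisubharmonic potential of $\Theta$ and $t_{D'}$ an equation of $D'$. By Equation \eqref{eq:ddc}, the function
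\[
u=\Psi+\phi_\Theta-\nu\log|t_{D'}|^2
\]
is plurisubharmonic on the part lying in $U$. By Proposition \ref{prop:order}, we have $u\le O(\log|\log|t||)$ near a general point of each boundary component. The maximum principle on transversal discs shows that $u$ is bounded above there. So $u$ extends as a plurisubharmonic function outside a subset of codimension two, and hence everywhere.

The currents $dd^cu$ glue to a closed positive current of class $\{\Theta\}-\nu D'$. Dividing by $\nu$, we get
\[
D'\preceq\frac1{2cm}\lambda+\frac{K^2}ch\preceq\frac\eps2\lambda+\frac{K^2}ch .
\]
This proves (ii) with $C=K^2/c$.
\end{proof}

\section{A criterion for hyperbolicity}

In this section we show that a family with few degenerations has a hyperbolic base. Throughout, $(Y,U,A)$ is a family, and we consider one of the following two situations.
\begin{enumerate}[(a)]
\item The family is arbitrary, and $H=\lambda$.
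\item The scheme $A$ is the Jacobian of a family of curves given by a morphism $U\to\M_{g,n}$ which extends to $Y\to\ol M_{g,n}$, and $H=\lambda+\sum_i\psi^{(i)}$.
\end{enumerate}
In (b), the divisor $D$ does not record separating nodes or collisions of marked points.

\begin{theorem}\label{thm:criterion}
There is $c_0>0$, depending only on $g$ and $n$, such that the following properties hold whenever $H$ is big and $2c_0D\preceq H$.
\begin{enumerate}[(i)]
\item No holomorphic map $\CC\to Y$ has Zariski dense image.
\item If $Y$ is not uniruled, then $H\preceq2c_0K_Y$.
\end{enumerate}
\end{theorem}

The bounds for $\lambda$ below are forms of the Arakelov inequality. They follow known arguments, see \cite{Na}, \cite{Zu} and \cite{Br2}. We include proofs because our period maps need not be generically finite. To bound $\psi^{(i)}$ we use the ampleness of the cotangent bundle along the fibers, an idea going back to Grauert \cite{Gr}.

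\begin{lemma}\label{lem:sym}
There are positive integers $k,b,b'$, depending only on $g$, with the following property. In situation (b), let $\xi$ be a tangent vector of $U$ whose image under $(C,p_i)\col U\to\M_{g,1}$ is nonzero. Then some section of
\[
\Sym^k\Omega_Y\otimes\O(b'\lambda-b\psi^{(i)}+kD)
\]
does not vanish on $\xi$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the cotangent bundle of $\ol\M_{g,1}$. On a smooth fiber $C$ of the universal curve we have
\[
0\to H^0(\omega_C^2)\otimes\O_C\to\Omega|_C\to\omega_C\to0 .
\]
We claim that $\Omega|_C$ is ample. By \cite{Ha}, it suffices to show that every nonzero quotient bundle $\mathcal Q$ has positive degree. The image $\mathcal Q'$ of the trivial subbundle is globally generated, and $\mathcal Q/\mathcal Q'$ is a quotient of $\omega_C$. So if $\deg\mathcal Q\le0$, then $\mathcal Q=\mathcal Q'$ and this bundle is trivial. This gives a map $\Omega|_C\to\O_C$ which is nonzero on the trivial subbundle. That is, a nonzero tangent vector of $\M_g$ lifts to a vector field along $C$. This contradicts the injectivity of the Kodaira--Spencer map.

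Let $\mathcal P$ be the stack of tangent lines of $\ol\M_{g,1}$. Every line bundle on $\mathcal P$ has a power descending to the coarse space, which is proper over $\ol M_g$. By the claim, $\O_{\mathcal P}(1)$ is relatively ample over $M_g$. So for suitable $k,b>0$, the bundle $\O_{\mathcal P}(k)(-b\psi)$ descends and is relatively generated over $M_g$. After twisting by a large multiple of the ample class $12\lambda-\delta$ of $\ol M_g$, it is generated over $M_g$ by global sections. Multiplying by an equation of the boundary, we get sections of $\Sym^k\Omega\otimes\O(b'\lambda-b\psi)$ with no common zero on the nonzero tangent vectors of $\M_{g,1}$. Taking powers, we can assume that $b'\lambda$ and $b\psi$ are Cartier on $\ol M_{g,1}$.

We pull these sections back to $U$. At the generic point of a boundary component not in $D$, the curve has stable reduction \cite{DM}. So the map to $\ol\M_{g,1}$ extends there and the sections are regular. At a component of $D$ the same holds after the base change $t=s^e$. Since $ds=s\,dt/(et)$, the poles have order at most $k$.
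\end{proof}

We set $c_0=3g$ in situation (a), and $c_0=3g+n(3gb'+k)/b$ in situation (b). If the map $(C,p_i)$ is constant, then $\psi^{(i)}$ is numerically trivial on $Y$. We ignore such indices $i$ below.

\begin{prop}\label{prop:entire}
If $f\col\CC\to Y$ has Zariski dense image, then $T(H)\lesssim c_0T(D)$.
\end{prop}

\begin{proof}
Write $f^*\varpi=\gamma\,dd^c|\zeta|^2$ outside $f^{-1}(D)$. By Equation \eqref{eq:loglog}, the current $f^*\Theta_\lambda$ has no atoms and $\av(\phi\circ f)=o(T_0)$. Hence $T(f^*\varpi)=T(\lambda)+o(T_0)$. We claim that
\begin{equation}\label{eq:arakelov}
T(\lambda)\lesssim\frac g2\,T(D).
\end{equation}
This is clear if $\gamma=0$. Otherwise, the bound on the holomorphic sectional curvature of the Siegel metric gives $dd^c\log\gamma\ge\frac2gf^*\varpi$ outside $f^{-1}(D)$. By the Ahlfors--Schwarz lemma, $\gamma\,|\zeta-\zeta_0|^2$ is bounded near each $\zeta_0\in f^{-1}(D)$. So on all of $\CC$ we have
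\[
dd^c\log\gamma\ge\frac2gf^*\varpi-f^*[D].
\]
Jensen's formula and Equation \eqref{eq:calculus} now give Equation \eqref{eq:arakelov}.

In situation (b), put $F=b'\lambda-b\psi^{(i)}+kD$. Evaluating a section from Lemma \ref{lem:sym} on $f'$, we get a nonzero holomorphic section $u$ of $f^*\O(F)$. It satisfies $\|u\|^2=O(\gamma_0^k)$, where $\gamma_0\,dd^c|\zeta|^2$ is the pull-back of a K\"ahler form. By Jensen's formula and Equation \eqref{eq:calculus},
\[
-T(F)\le\av(\log\|u\|)+O(1)\lesssim0 .
\]
Thus $b\,T(\psi^{(i)})\lesssim b'\,T(\lambda)+k\,T(D)$. The result follows from Equation \eqref{eq:arakelov}.
\end{proof}

\begin{prop}\label{prop:canonical}
If $Y$ is not uniruled, then $H\preceq c_0(K_Y+D)$.
\end{prop}

\begin{proof}
Fix a movable class $\alpha$. By Section \ref{sec:positivity}, we have $K_Y\cdot\alpha\ge0$ and $\mu_{\max}(\Omega_Y)\le K_Y\cdot\alpha$.

We first extend the Hodge bundle to a reflexive sheaf $\EE$ on $Y$. Near a general point of $E$, let $\EE'$ be the Hodge bundle of the semi-abelian scheme obtained after the base change $t=s^e$. It has the frame $dz_1,\dots,dz_g$. In this frame the Hodge metric is $G$ and the Kodaira--Spencer map is $d\tau$, up to constants. We let $\EE$ be the sheaf of invariant sections of $\EE'$. Its pull-back lies between $t\EE'$ and $\EE'$, and equals $\EE'$ if $E\not\subset D$. So Equations \eqref{eq:tau} and \eqref{eq:G} give:
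\begin{enumerate}[(1)]
\item $\lambda\preceq c_1(\EE)+gD$;
\item local sections of $\EE$ and of $\EE^\vee(-D)$ have norms of at most logarithmic growth near the general points of the boundary;
\item the Kodaira--Spencer map extends to $\kappa\col\EE\to\EE^\vee\otimes\Omega_Y(D)$.
\end{enumerate}

By Griffiths' curvature formula, the Hodge metric is seminegative on $\EE^\vee$ and on $\ker\kappa$. Let $\mathcal G$ be a subsheaf of $\EE^\vee(-D)$ or of $\ker\kappa$. The logarithm of the norm of a local generator of $\det\mathcal G$ is plurisubharmonic on $U$, and by (2) it extends across the boundary. Hence $c_1(\mathcal G)\preceq0$. In particular, $\mu_{\max}(\EE^\vee)\le D\cdot\alpha$.

Let $\mathcal F\subset\EE$ be semistable of maximal slope. If this slope is positive, then $\mathcal F\not\subset\ker\kappa$, and so
\[
\mu_{\max}(\EE)\le\mu_{\max}\bigl(\EE^\vee\otimes\Omega_Y(D)\bigr)\le(K_Y+2D)\cdot\alpha .
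\]
If the slope is not positive, the inequality between the outer terms is clear. By (1), we get $\lambda\cdot\alpha\le3g\,(K_Y+D)\cdot\alpha$.

In situation (b), Lemma \ref{lem:sym} gives a nonzero map $\O(b\psi^{(i)}-b'\lambda-kD)\to\Sym^k\Omega_Y$. Comparing slopes,
\[
b\,\psi^{(i)}\cdot\alpha\le b'\lambda\cdot\alpha+k\,(K_Y+D)\cdot\alpha .
\]
Thus $H\cdot\alpha\le c_0(K_Y+D)\cdot\alpha$ for every movable $\alpha$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
We have $\frac12H\preceq H-c_0D$, so $H-c_0D$ is big. A Zariski dense entire curve would satisfy $T(H)-c_0T(D)\ge cT_0-O(1)$ with $c>0$, contradicting Proposition \ref{prop:entire}. If $Y$ is not uniruled, Proposition \ref{prop:canonical} gives $\frac12H\preceq H-c_0D\preceq c_0K_Y$.
\end{proof}

\section{The hyperbolicity of the moduli space of roots}

In this section we prove the main theorems and then apply them to specializations.

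\subsection{Roots of large order}

We first turn a root into a section of small height. Let $\eta=1/q_0$ for an integer $q_0\ge3$, and put $k_0=q_0^n$. We write $|\cdot|$ for the maximum norm on $\RR^n$. By Dirichlet's theorem, for every $\xi\in\RR^n$ there are $1\le k\le k_0$ and $b\in\ZZ^n$ with $|k\xi-b|\le\eta$.

Given a principally polarized abelian scheme with sections $Q_1,\dots,Q_n$, we let $Z(N,k_0)$ be the closed subset of the base where one of the following holds:
\begin{itemize}
\item the fiber has a nonzero proper abelian subvariety of degree at most $N$;
\item $\sum b_iQ_i=0$ for some $b\in\ZZ^n$ with $0<|b|\le Nk_0$.
\end{itemize}
Outside this subset, a point is $N$-special if and only if it is torsion of order at most $N$.

\begin{lemma}\label{lem:dirichlet}
Let $(Y,U,A)$ be a family with sections $Q_1,\dots,Q_n,R$ such that $rR=\sum a_iQ_i$, for some $r\ge1$ and $a\in\ZZ^n$. Assume that $Z(N,k_0)\subset U$ is empty. Then one of the following holds.
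\begin{enumerate}[(i)]
\item There is a section $P$ with $\beta_P\le n\eta^2\sum\beta_{Q_i}$ whose value at some point is not $N$-special.
\item There are $1\le k\le k_0$ and $b\in\ZZ^n$ such that $ka=rb$ and $kR-\sum b_iQ_i$ is torsion of order at most $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Dirichlet's theorem to $a/r$, and put $P=kR-\sum b_iQ_i$ and $a'=ka-rb$. Then $rP=\sum a'_iQ_i$ and $|a'/r|\le\eta$. By Equation \eqref{eq:cs}, the form $\beta_P$ satisfies the bound in (i). So we can assume that $P$ is $N$-special at every point. As $U$ is irreducible, $jP=0$ for some $1\le j\le N$. If $a'=0$, we are in case (ii).

If $a'\neq0$, then $\sum a'_i\alpha_{Q_i}=0$. Apply Dirichlet's theorem to $\xi=a'/|a'|$, obtaining $k'$ and $b'$. We have $|b'|=k'$, so $0<|b'|\le k_0$. Put $P'=\sum b_i'Q_i$. Then $\alpha_{P'}=\sum(b'_i-k'\xi_i)\alpha_{Q_i}$, so $\beta_{P'}$ satisfies the bound in (i). Since $Z(N,k_0)$ is empty, $P'$ is nowhere $N$-special.
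\end{proof}

\begin{theorem}\label{thm:main}
Let $g\ge2$ and $n\ge0$. There are an integer $r_0$ and a proper Zariski closed subset $Z\subset M_{g,n}$ with the following property. Let $\ol M$ be a component of order at least $r_0$ of a compactified coarse moduli space of roots over $\ol M_{g,n}$, and let $M^\circ$ be the preimage of $M_{g,n}\setminus Z$.
\begin{enumerate}[(i)]
\item Every holomorphic map $\CC\to\ol M$ whose image meets $M^\circ$ is constant.
\item Every subvariety $V\subset\ol M$ of positive dimension meeting $M^\circ$ is of general type. More precisely, on a resolution $Y$ of $V$ we have
\[
\lambda+\sum_i\psi^{(i)}\preceq2c_0K_Y .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We work in situation (b), with $Q_i=(2g-2)p_i-K_C$. Take $c_0$ from Theorem \ref{thm:criterion} and $c_1$ from Lemma \ref{lem:height}. Take $N$ and $C$ from Theorem \ref{thm:theta} with $\eps=1/4c_0$. Choose $\eta$ so small that
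\[
Cc_1n^2\eta^2\le1/4c_0 .
\]
Put $Z=Z(N,k_0)$ and $r_0=2gNk_0+1$. The set $Z$ is proper, because on a very general pointed curve the Jacobian is simple and the $Q_i$ are independent.

Let $\ol M$ come from a component $\M$ of $\M^r_{g,n}(\R)$, with universal root $L$. The section $R=(2g-2)L-(\deg L)K_C$ of the Jacobian satisfies $rR=\sum a_iQ_i$. If $dR$ lies in the group generated by the $Q_i$, then $L^{(2g-2)d}\in\Lambda$. Hence
\begin{equation}\label{eq:order}
\text{on $\M$, the order of $R$ modulo $Q_1,\dots,Q_n$ is larger than $Nk_0$.}
\end{equation}

The objects parametrized by $M^\circ$ have no nontrivial automorphisms. Indeed, an automorphism fixes $R$ and the $Q_i$. If $n\ge1$, then $Q_1$ is not $N$-special, by the definition of $Z$. If $n=0$, then $R$ is torsion of constant order larger than $N$, so it is not $N$-special. By Theorem \ref{thm:theta}(i), the automorphism acts trivially on the Jacobian, hence on the curve. So the universal curve and the sections $Q_i$ and $R$ are defined over $M^\circ$.

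Let $V$ be as in (ii). Choose a resolution $Y\to V$ such that the preimage $U$ of $M^\circ$ is the complement of a simple normal crossing divisor. This gives a family $(Y,U,A)$. The map from $U$ to $M_{g,1}^n$, or to $M_g$ if $n=0$, is generically finite onto its image. So $H$ is big, by the ampleness statements in Section \ref{sec:roots}.

We apply Lemma \ref{lem:dirichlet}. In case (ii) of the lemma, the section $kR-\sum b_iQ_i$ is killed by $r$ on all of $\M$. Its order is then constant on $\M$, and so at most $N$. This contradicts Equation \eqref{eq:order}. We therefore have a section $P$ as in case (i). By Lemma \ref{lem:height}, the class $h=c_1n^2\eta^2H$ bounds its height. Theorem \ref{thm:theta} gives
\[
D\preceq\eps\lambda+Ch\preceq\frac1{2c_0}H .
\]
Thus Theorem \ref{thm:criterion} applies to $Y$, for every $V$.

Suppose that $f\col\CC\to\ol M$ is nonconstant and meets $M^\circ$. Let $V$ be the Zariski closure of its image. Then $f$ lifts to $Y$ with Zariski dense image, contradicting Theorem \ref{thm:criterion}(i). This proves (i).

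For any $V$, item (i) shows that no rational curve passes through a general point of $Y$. So $Y$ is not uniruled, and Theorem \ref{thm:criterion}(ii) gives $H\preceq2c_0K_Y$. As $H$ is big, so is $K_Y$.
\end{proof}

We now turn to abelian schemes. Let $(\ol S,S,A)$ be a family, and let $Q_1,\dots,Q_n$ be linearly independent sections, generating a group $\Lambda$. A \emph{division cover} is a connected component $S'$ of the locus $\{R\in A:rR=Q\}$, for some $r\ge1$ and $Q\in\Lambda$. It is finite and \'etale over $S$. Its \emph{order} is the order of the tautological section $R$ modulo $\Lambda$. We let $\ol{S'}$ be the normalization of $\ol S$ in $S'$.

\begin{theorem}\label{thm:abelian}
Assume that the period map of $A$ is generically finite onto its image, and that the geometric generic fiber is simple. There are an integer $r_0$ and a proper Zariski closed subset $Z\subset S$ with the following property. Let $S'$ be a division cover of order at least $r_0$, and let $S^\circ\subset S'$ be the preimage of $S\setminus Z$.
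\begin{enumerate}[(i)]
\item Every holomorphic map $\CC\to\ol{S'}$ whose image meets $S^\circ$ is constant.
\item Every subvariety of $\ol{S'}$ of positive dimension meeting $S^\circ$ is of general type.
\end{enumerate}
\end{theorem}

\begin{proof}
We work in situation (a). Let $F_i$ be given by Lemma \ref{lem:height}(i) for $Q_i$. Since $\lambda$ is big on $\ol S$, there is $c_1$ such that each $c_1\lambda-F_i$ is $\QQ$-linearly equivalent to an effective divisor. Let $Z_1\subset S$ be the union of the supports of these divisors and of the locus where the period map is not quasi-finite. Choose $N$, $C$, $\eta$ and $r_0$ as in the proof of Theorem \ref{thm:main}, and put $Z=Z_1\cup Z(N,k_0)$. Our hypotheses ensure that $Z\ne S$.

Let $(Y,U,A)$ be obtained by resolving a subvariety meeting $S^\circ$. Since $U$ avoids $Z_1$, the class $\lambda$ is big on $Y$, and $c_1\lambda$ bounds the height of each $Q_i$. Case (ii) of Lemma \ref{lem:dirichlet} is excluded as before, because $r_0>Nk_0$. So Theorem \ref{thm:theta} gives $2c_0D\preceq\lambda$. We conclude by Theorem \ref{thm:criterion}, as in the last two paragraphs of the previous proof.
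\end{proof}

\subsection{Specialization}

The next lemma applies in the setting of either theorem, with the corresponding group $\Lambda$. It is a variant of the argument for N\'eron's specialization theorem, see \cite[Chapter 11]{Se}.

Let $q\ge r_0$ be a power of $2$. Up to translation by $\Lambda$, the space of $q^2$-th roots of an element $Q\in\Lambda$ depends only on the class of $Q$ in $\Lambda/q^2\Lambda$. Let $\mathcal S$ be the disjoint union, over these finitely many classes, of the components of order at least $q$.

\begin{lemma}\label{lem:lift}
Let $s$ be a point of the base with values in a field $F$ over which the data are defined. If $\Lambda$ does not specialize injectively at $s$, then $s$ lifts to an $F$-point of $\mathcal S$.
\end{lemma}

\begin{proof}
There is a primitive element $Q\in\Lambda$ such that $Q(s)$ is torsion. If $qQ(s)$ has odd order, then some multiple of it is a $q^2$-th root of $qQ(s)$. This root is defined over $F$. If its component has order $d$, then $dqQ\in q^2\Lambda$, and so $q$ divides $d$.

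If $qQ(s)$ has even order, then some multiple of $Q(s)$ has order exactly $q$. This point is a $q^2$-th root of zero. Its component has order $q$, because $\Lambda$ is torsion-free.
\end{proof}

\begin{corollary}\label{cor:mero}
Let $(C,p_1,\dots,p_n)$ be a smooth pointed curve of genus $g\ge2$ over the field of meromorphic functions on $\CC$. Assume that its moduli map $\CC\to\ol M_{g,n}$ is nonconstant and meets $M_{g,n}\setminus Z$. Then $\omega_C,p_1,\dots,p_n$ are linearly independent in $\Pic(C)$, and every torsion element of the quotient of $\Pic(C)$ by their span has order less than $r_0$.
\end{corollary}

\begin{proof}
A point of a projective variety with values in this field is a holomorphic map from $\CC$. If either claim failed, the moduli map would lift to a component of order at least $r_0$, using Lemma \ref{lem:lift} for the first claim. This contradicts Theorem \ref{thm:main}(i).
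\end{proof}

\begin{corollary}\label{cor:lang}
Assume the Bombieri--Lang conjecture, and let $k\subset\CC$ be a number field.
\begin{enumerate}[(i)]
\item The classes $\omega_C,p_1,\dots,p_n$ are linearly independent in $\Pic(C)$ for all $n$-pointed curves of genus $g\ge2$ over $k$ outside $Z$, except for finitely many $\ol k$-isomorphism classes.
\item Let $A\to S$ be defined over $k$ and satisfy the hypotheses of Theorem \ref{thm:abelian}. Then the points $s\in S(k)$ for which $A(S)\to A_s(k)$ is not injective are not Zariski dense.
\end{enumerate}
\end{corollary}

\begin{proof}
In (ii), the group $A(S)$ is finitely generated by the Lang--N\'eron theorem, and its torsion subgroup always specializes injectively. So it suffices to treat a free subgroup $\Lambda$ of finite index.

In both cases $\mathcal S$ is defined over $k$. Let $\Sigma$ be the set of $k$-points of its coarse space which do not lie over $Z$. By Lemma \ref{lem:lift}, it suffices to show that $\Sigma$ is finite. Otherwise, the Zariski closure of $\Sigma$ has an irreducible component $V$ of positive dimension. Its $k$-points are dense, so $V$ is defined over $k$. It is of general type by Theorem \ref{thm:main} or Theorem \ref{thm:abelian}, which contradicts the conjecture.
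\end{proof}

\begin{remark}\label{rem:sharp}
Both kinds of points in $Z$ occur as exceptions. Take $\R=(1,-1,0)$ and $r$ odd. On a hyperelliptic curve with two marked Weierstrass points, $\O(p_1-p_2)$ is an $r$-th root of itself. So this unirational locus lifts to a component of order $r$. Next take $g=2$ and $n=0$. Gluing a fixed elliptic curve $E_0$ to the Legendre family along the $2$-torsion gives a family of Jacobians over a rational curve. All torsion points of $E_0$ are sections of this family.

The hypothesis $g\ge2$ is also necessary. For $g=1$ and $\R=(1,-1,0)$, the point $p_1$ is determined by $p_2$ and $L$. So the moduli space of roots is birational to the rational surface $M_{1,2}$ for every $r$.
\end{remark}

\begin{thebibliography}{BDPP}

\bibitem[AV]{AV} D. Abramovich and A. V\'arilly-Alvarado, \emph{Level structures on abelian varieties, Kodaira dimensions, and Lang's conjecture}, Adv. Math. 329 (2018).

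\bibitem[APS]{APS} A. Abreu, M. Pacini and M. Secco, \emph{On moduli spaces of roots in algebraic and tropical geometry}, arXiv:2204.13471.

\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry of algebraic curves, II}, Springer, 2011.

\bibitem[BT]{BT} B. Bakker and J. Tsimerman, \emph{The geometric torsion conjecture for abelian varieties with real multiplication}, J. Differential Geom. 109 (2018).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[Br1]{Br1} Y. Brunebarbe, \emph{A strong hyperbolicity property of locally symmetric varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[Br2]{Br2} Y. Brunebarbe, \emph{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures}, arXiv:2007.12965.

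\bibitem[BHJ]{BHJ} J. I. Burgos Gil, D. Holmes and R. de Jong, \emph{Singularities of the biextension metric for families of abelian varieties}, Forum Math. Sigma 6 (2018).

\bibitem[CP]{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem[CCC]{CCC} L. Caporaso, C. Casagrande and M. Cornalba, \emph{Moduli of roots of line bundles on curves}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[CEFS]{CEFS} A. Chiodo, D. Eisenbud, G. Farkas and F.-O. Schreyer, \emph{Syzygies of torsion bundles and the geometry of the level $\ell$ modular variety over $\ol{\mathcal M}_g$}, Invent. Math. 194 (2013).

\bibitem[Co]{Co} M. Cornalba, \emph{Moduli of curves and theta-characteristics}, in: Lectures on Riemann surfaces, World Scientific, 1989.

\bibitem[Da]{Da} S. David, \emph{Minorations de hauteurs sur les vari\'et\'es ab\'eliennes}, Bull. Soc. Math. France 121 (1993).

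\bibitem[DM]{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969).

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fa]{Fa} G. Farkas, \emph{The birational type of the moduli space of even spin curves}, Adv. Math. 223 (2010).

\bibitem[FL]{FL} G. Farkas and K. Ludwig, \emph{The Kodaira dimension of the moduli space of Prym varieties}, J. Eur. Math. Soc. 12 (2010).

\bibitem[FV]{FV} G. Farkas and A. Verra, \emph{The geometry of the moduli space of odd spin curves}, Ann. of Math. 180 (2014).

\bibitem[GG]{GG} Z. Gao and K. Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}, arXiv:2608.22285.

\bibitem[Ge]{Ge} T. Ge, \emph{Intersecting subvarieties of abelian schemes with group subschemes I}, arXiv:2411.16108.

\bibitem[Gr]{Gr} H. Grauert, \emph{Mordells Vermutung \"uber rationale Punkte auf algebraischen Kurven und Funktionenk\"orper}, Publ. Math. IH\'ES 25 (1965).

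\bibitem[GKP]{GKP} D. Greb, S. Kebekus and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. 43 (1971).

\bibitem[HS]{HS} M. Hindry and J. H. Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. 93 (1988).

\bibitem[Ja]{Ja} T. J. Jarvis, \emph{Geometry of the moduli of higher spin curves}, Internat. J. Math. 11 (2000).

\bibitem[LY]{LY} N. Looper and J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

\bibitem[Mu]{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

\bibitem[Na]{Na} A. M. Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. 129 (1989).

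\bibitem[NW]{NW} J. Noguchi and J. Winkelmann, \emph{Nevanlinna theory in several complex variables and Diophantine approximation}, Springer, 2014.

\bibitem[Se]{Se} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem[Si]{Si} J. H. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. 342 (1983).

\bibitem[Zu]{Zu} K. Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. 4 (2000).

\end{thebibliography}

\end{document}
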